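# Provably Gapped Fractional Quantum Hall States of Rydberg Polaritons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct fractional quantum Hall states of Rydberg polaritons and prove that they are gapped for any number of particles. The polaritons live in an array of blockaded atomic ensembles coupled to one photonic Landau level. Their ground states are exact $\nu=1/2$ Laughlin states, and we bound the gap explicitly without projecting onto a band. On every sufficiently large torus at half filling, there are exactly two ground states, with Hall conductance of magnitude $1/2$. The same proof gives a size-independent gap for hardcore bosons in the Kapit–Mueller model, a spin-$1/2$ fractional Chern insulator with only two-body exchange. Combined with a recent continuum theorem, it also yields gapped non-Abelian Moore–Read states of polaritons and of spins on the plane.

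---

A fractional Chern insulator [1] owes its robustness to an energy gap that stays open as the system grows. Building on a scheme for dipolar spins [2], Maghrebi *et al.* [3] proposed such a phase for Rydberg polaritons. They found a Chern band of flatness about 10 and identified the $\nu=1/2$ Laughlin state by diagonalizing lattices of up to $8\times4$ sites. Later Rydberg proposals [4] have added realism and larger-scale numerical evidence. In parallel, twisted cavities have supplied Landau levels for photons [5], in which polaritonic Laughlin states were proposed [6] and observed for two particles [7]. Exact lattice ground states are also known [8,9]. To our knowledge, a size-independent gap has not been proved for any of these lattice models.

Gap proofs have recently appeared for *continuum* Hamiltonians projected to one band. They cover the fermionic Laughlin state [10], the bosonic Laughlin state on the plane and cylinder, and the bosonic Moore–Read state on the plane and sphere [11]. On the torus, a proof exists for fermions in the thin limit [12]. Liu and Zhu [13] extended the fermionic result to weakly deformed Landau levels, still with a projected interaction. For lattice models, recent work supports the gap numerically and leaves its proof open [9,14].

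In this Letter, we prove a gap for unprojected lattice models of polaritons and of spins. For example, take a square array with five ensembles per cavity mode. The gap above the Laughlin states is then at least $\eta^2J/240$ at every particle number, where $J$ is the linewidth of electromagnetically induced transparency (EIT) and $\eta$ is the Rydberg fraction of a polariton. The three diagnostics computed for small clusters in Ref. [3], namely degeneracy, gap and Chern number, are thus established for our models at all large sizes.

The idea is as follows. In a dark state, the Rydberg amplitude on a site is proportional to the light field there. Blockade therefore forces the two-photon amplitude to vanish on every site. This amplitude is analytic in position, so on a dense enough array it vanishes everywhere, which is the defining property of Laughlin states. Two obstacles separate this observation from a gap. First, polaritons and photons have different inner products, and the mismatch grows exponentially with particle number. Second, blockade is an infinitely strong interaction, so it cannot be treated as small compared with the band gap. We overcome both with estimates that do not depend on particle number.

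***Constructing the polariton Hamiltonian.***—Consider a degenerate family of cavity modes forming a lowest Landau level (LLL). We use a complex coordinate $z$ in which each mode, or flux quantum, occupies area $\pi$, and write $d\nu=d^2z/\pi$. The operator $a(z)$ removes a photon from the coherent orbital $|z\rangle$. The photon number is $\int a^\dagger a\,d\nu$, and $[a(z),a^\dagger(z)]=1$ on the plane.

Small ensembles sit at points $z_A$ with a nonzero minimum separation. As in Refs. [3,15], $P_A^\dagger$ and $S_A^\dagger$ create collective intermediate-state and Rydberg excitations. On two-photon resonance,

$$H_0=\sum_A\Big\{-\Delta P_A^\dagger P_A+\big[P_A^\dagger\big(g_Aa(z_A)+\Omega_AS_A\big)+\mathrm{h.c.}\big]\Big\}.\tag{1}$$

We model blockade by truncating the boson $S_A$ to at most $k$ quanta. Ordinary blockade is $k=1$, and three-body blockade is $k=2$. Different ensembles do not interact directly. Eliminating $P_A$ to leading order in a large detuning $\Delta>0$ gives the model that we analyze,

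$$H=\sum_AJ_A\,[S_A+\beta_Aa(z_A)]^\dagger[S_A+\beta_Aa(z_A)].\tag{2}$$

Here $J_A=|\Omega_A|^2/\Delta\ge J>0$ and $\beta_A=g_A/\Omega_A$. Both are bounded and may vary between sites.

A single dark polariton has photon amplitude $f(z)$ in the LLL and Rydberg amplitudes $-\beta_Af(z_A)$. These states form an exactly flat band at zero energy. Their squared norm is $\langle f|G|f\rangle$, where

$$G=1+\sum_A|\beta_A|^2|z_A\rangle\langle z_A|.\tag{3}$$

The commutator matrix of the untruncated modes $S_A+\beta_Aa(z_A)$ is the identity plus a positive matrix. All bright polaritons therefore have energy at least $J$.

***Gapped fractional quantum Hall states of polaritons.***—Our reference point is the continuum contact interaction

$$V_k=\frac1{k!}\int a^\dagger(z)^{k+1}a(z)^{k+1}\,d\nu .\tag{4}$$

On the plane, it assigns unit energy to $k+1$ particles with zero relative angular momentum. The zero modes of $V_1$ are the Laughlin state $\prod_{i<j}(z_i-z_j)^2$ and its quasihole and edge excitations. Those of $V_2$ are the Moore–Read state $\mathrm{Pf}[1/(z_i-z_j)]\prod_{i<j}(z_i-z_j)$ and its corresponding excitations [16]. We say that a positive operator has gap at least $\gamma$ if it has no spectrum in $(0,\gamma)$ at any particle number. We use the gap bounds

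$$\gamma_1=1/14,\qquad\gamma_2=2/15\tag{5}$$

for $V_1$ and $V_2$. We prove the first in Sec. S1, on the plane and on large tori. The second is the computer-assisted theorem of Seidel and Tang [11] for the plane.

Each zero mode $|\Phi\rangle$ of $V_k$ defines a polariton state

$$|\Psi\rangle=\exp\Big[-\sum_A\beta_AS_A^\dagger a(z_A)\Big]|\Phi\rangle.\tag{6}$$

For untruncated bosons, this state is annihilated by every $S_A+\beta_Aa(z_A)$. It also respects the blockade, because $a(z_A)^{k+1}|\Phi\rangle=0$. It is therefore an exact zero mode of both Eq. (1) and Eq. (2), and its all-photon component is $|\Phi\rangle$.

Our gap bound involves three properties of the array, none of which requires a many-body calculation. Let $G_-\le G\le G_+$, with $G_->0$. Let $p<1$ bound the weight of any site mode $S_A$ in the dark band. Finally, let $\sigma\ge0$ satisfy

$$\sum_A|\beta_A|^{2k+2}|F(z_A)|^2\ge\sigma\int|F|^2d\nu\tag{7}$$

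for all $F$ in the LLL of a particle of charge $k+1$. Define

$$\mu=\frac{k!\,\sigma}{G_-^{k+1}}\Big[\gamma_k-(k+1)^2\ln\frac{G_+}{G_-}\Big].\tag{8}$$

Our main result is the following. *If $\mu>0$, the states (6) are the only zero modes of $H$, and at every particle number the rest of the spectrum lies at or above*

$$E_{\rm gap}=J\Big[1+\frac{c_k}{(1-p)^k\mu}\Big]^{-1},\qquad c_1=2,\quad c_2=24.\tag{9}$$

*This holds on the plane for $k=1,2$. For $k=1$, it also holds on every torus whose shortest period exceeds an absolute constant, with any boundary twists.*

Section S2 shows that $\mu$ bounds the gap of the on-site interaction within the dark band. Section S3 then restores the bright bands and the exact blockade.

Consider first a uniform square array with flux $\phi\le1/4$ per site, and define the Rydberg fraction $\eta=|\beta|^2/(\phi+|\beta|^2)$. Section S4 shows that Eq. (9) holds with $p=1.01\phi\eta$ and

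$$\mu=k!\,\phi^k\eta^{k+1}(1-e_{k+1})\big[\gamma_k-2(k+1)^2\operatorname{artanh}(\eta e_1)\big],\tag{10}$$

where $e_n=\vartheta\big(\tfrac1{2n\phi}\big)^2-1$ and $\vartheta(x)=\sum_{m\in\mathbb Z}e^{-\pi xm^2}$. This is positive at every Rydberg fraction when $\phi\le1/4$ for $k=1$, and when $\phi\le1/5$ for $k=2$. At $\phi=1/5$,

$$E_{\rm gap}\ge\frac{\eta^2J}{240}\ \ \text{(Laughlin)},\qquad E_{\rm gap}\ge\frac{\eta^3J}{7000}\ \ \text{(Moore–Read)}.\tag{11}$$

The topological diagnostics now follow. On a torus with $2N$ flux quanta, $V_1$ has exactly two zero modes with $N$ particles and none with more [17]. Hence $H$ has exactly two ground states at half filling, and both a neutral excitation and an added polariton cost at least $E_{\rm gap}$. The map (6) is injective, smooth in the boundary twists, and gauge covariant. It is thus an isomorphism from the continuum ground-state bundle, whose Chern number has magnitude one [18]. This gives $|\sigma_{xy}|=1/2$ per ground state.

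The array need not be periodic. On the plane, a separated set obeys an unweighted inequality of the form (7) with $\sigma>0$ exactly when its lower Beurling density exceeds $k+1$ sites per flux quantum [19]. Take any such array, with $|\beta_A|$ between fixed positive multiples of $\beta$. Then $G_+/G_-=1+O(\beta^2)$, so the system is gapped for all small enough $\beta>0$, however irregular the positions and atom numbers are.

This density threshold is sharp for a statement covering all particle numbers. At or below it, there are dark states of $k+1$ particles that are orthogonal to the states (6) and have arbitrarily small blockaded components. Deleting those components leaves states of arbitrarily low energy.

***A gapped fractional Chern insulator of spins.***—The proof also applies to flip-flop Hamiltonians of the form used in Ref. [3]. Label a square lattice by complex integers $n_A$, set $z_A=\sqrt{\pi\phi}\,n_A$ with rational $\phi$, and let $\chi(x+iy)=(-1)^{x+y+xy}$. The Kapit–Mueller model [8] is

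$$H_{\rm KM}=\sum_{A,B}t_{AB}S_A^\dagger S_B,\qquad t_{AB}=J\chi(n_A-n_B)\,e^{-\frac\pi2(1-\phi)|n_A-n_B|^2+i\pi\phi\,\mathrm{Im}(n_A\bar n_B)}.\tag{12}$$

For $k=1$, this is a spin-$1/2$ XY model. For $k=2$, it is a spin-1 model with $S=|0\rangle\langle1|+\sqrt2|1\rangle\langle2|$ [9]. Both couple spins only in pairs.

The flat band of $t_{AB}$ consists of LLL functions sampled on the lattice. Section S4 shows that Eqs. (9) and (10) hold with $\eta=1$ and with $J$ replaced by the band gap of $t_{AB}$, which is positive. On a torus, we take even side lengths and sum the hopping over images.

*Thus the hardcore Kapit–Mueller model has a size-independent gap above its Laughlin states for every rational $0<\phi\le1/4$, on the plane and on large tori. On the plane, its spin-1 version is gapped above its Moore–Read states for $0<\phi\le1/5$.* At $\phi=1/5$, the two gaps are at least $J/540$ and $J/16000$. For $k=1$, the twofold degeneracy and $|\sigma_{xy}|=1/2$ follow as before.

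***Experimental considerations.***—For $k=1$, Eq. (2) calls for the ingredients of Ref. [7], with the atomic cloud divided into ensembles. Each ensemble should be small compared with the blockade radius and the mode waist. Their spacing should make intersite van der Waals shifts negligible. All fields are static, and one Rydberg level suffices, in place of the six levels and site-dependent dressing of Ref. [3]. The price is a degenerate multimode cavity.

As an illustration, take $\Omega/2\pi=30$ MHz, $\Delta/2\pi=300$ MHz and $\eta=0.8$. Equation (11) then guarantees a gap of $2\pi\times8$ kHz for the model (2). The cavity and Rydberg decay rates assumed in Ref. [3] correspond to a polariton loss rate of about $2\pi\times3$ kHz.

The spin model (12) can be reached in two ways. The first uses exchange mediated by a photonic Landau level [20]. By Eq. (S16), $t_{AB}$ is the overlap matrix of coherent orbitals at flux $\phi-1$ per site, up to signs $\chi(n_A)$ that the control beams can supply. A far-detuned twisted cavity therefore produces Eq. (12) at second order. For $k=2$, this requires only a three-level ladder with Raman couplings in the ratio $1:\sqrt2$.

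The second way uses the dipolar array of Ref. [3], with undressed exchange $V_{\rm dd}/|n_A-n_B|^3$ and rapidly modulated light shifts, in the spirit of Ref. [21]. The bonds of each displacement $\pm n$ split into two sets of disjoint pairs. Devote a fraction $|n|^3|t_{AB}|/V_{\rm dd}$ of the time to each set. During that time, lock the relative phase within each pair to $\arg t_{AB}$, and average all other relative phases away. In any remaining time, average all of them away. At $\phi=1/5$, the fractions sum to less than $2.5J/V_{\rm dd}$. The time-averaged Hamiltonian is then Eq. (12) with $J=0.4V_{\rm dd}$, up to a multiple of the particle number.

The gap also makes the topological filter of Refs. [3,22] quantitative. If the intermediate state decays at rate $2\Gamma$, then $1/\Delta$ in Eq. (2) becomes $1/(\Delta+i\Gamma)$. Conditioned on no scattering, evolution for a time $T$ differs in norm from the projector onto the states (6) by at most $\exp[-E_{\rm gap}T\,\Gamma\Delta/(\Delta^2+\Gamma^2)]$. The filtering rate is thus independent of particle number. The success probability is still set by the overlap with the input.

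***Outlook.***—Our theorems concern the effective Hamiltonians (2) and (12). They do not establish a gap for the static dipolar couplings of Ref. [3]. Nor do they cover perturbations that destroy the exact zero modes, such as mode splittings or a finite modulation frequency. Extending the stability theorem for continuum fermions [23] to these lattices is the natural next step.

Better continuum constants can be inserted directly into Eq. (8). For instance, Ref. [11] reports a candidate proof by Shen of $\gamma_1=1/3$, which we have not used. On the plane, that value would give a gap of $\eta^2J/50$ at $\phi=1/4$.

---

## Supplementary Material: Proof of the gap

We first bound the gap of $V_1$ on the plane and torus. We then carry a continuum gap to the dark band, and from there to the blockaded system. Finally, we evaluate the constants for square arrays.

Throughout, $L$ is the shortest period of the torus, with $L=\infty$ on the plane. Constants in $O(L^{-3})$ do not depend on particle number or twists. All many-body operators below are bounded at fixed particle number.

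### S1. The continuum gap on the plane and torus

The expansion (S5) and the two families of inequalities behind Eqs. (S6) and (S7) are due to Seidel and Tang [11], who quote a simple combination giving $3/250$ on the plane. We derive them in a local form that holds on the torus, and we choose our own weights. We do not claim the best planar constant.

*Local expansion.* An LLL function of charge $n$ is $F=f(z)e^{-n|z|^2/2}$, with $f$ entire. Define $F_m$ by

$$F(z+\zeta)=e^{in\,\mathrm{Im}(\bar z\zeta)-n|\zeta|^2/2}\sum_m\frac{(\sqrt n\,\zeta)^m}{\sqrt{m!}}F_m(z).$$

Then $F_m=e^{-n|z|^2/2}(\partial-n\bar z)^mf/\sqrt{n^mm!}$ is the isometric image of $F$ in the $m$th Landau level. On both the plane and the torus,

$$\int\bar F_mF'_{m'}\,d\nu=\delta_{mm'}\int\bar FF'\,d\nu.\tag{S1}$$

The same holds for vector-valued functions.

Expanding the fields $a$ and $B=a^2/\sqrt2$ in this way defines $a_m(z)$ and $B_l(z)$. Write $V=V_1$ and $[\![X]\!]=2\int X(z)\,d\nu$. By Eq. (S1), for every $l$,

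$$[\![B_l^\dagger B_l]\!]=V,\qquad[\![B_l^\dagger VB_l]\!]=[\![B_0^\dagger VB_0]\!]\equiv U\ge0.$$

The torus kernel $K(z,z')=[a(z),a^\dagger(z')]$ is the sum of the planar kernel over images. Hence $[a_m,a_{m'}^\dagger]=\delta_{mm'}+\epsilon_{mm'}(z)$, with

$$|\epsilon_{mm'}|\le\sum_{\omega\ne0}|\langle m|D(\omega)|m'\rangle|\le\big(\sqrt{m+3}+\sqrt{m'}\big)^3\,O(L^{-3}).\tag{S2}$$

Here $\omega$ runs over the periods, and $D$ is the displacement operator of an oscillator with lowering operator $c$. The second inequality follows by applying $\omega D=[c,D]$ three times and using $\sum_{\omega\neq0}|\omega|^{-3}=O(L^{-3})$.

*Three-body terms.* Define $C_{q,n}$ by

$$\sum_{m,l}a_mB_l\frac{x^my^l}{\sqrt{m!\,l!}}=\sum_{q,n}C_{q,n}\frac{r^qZ^n}{\sqrt{q!\,n!}},\qquad r=\frac{\sqrt2x-y}{\sqrt3},\quad Z=\frac{x+\sqrt2y}{\sqrt3}.$$

The variable $Z$ is the center of mass of the three particles. Thus $C_{q,0}(z)$ is an LLL field of charge 3, and $C_{q,n}$ is its $n$th expansion coefficient. Set $E_q=3\int C_{q,0}^\dagger C_{q,0}\,d\nu\ge0$. A symmetric function has no term linear in the relative coordinates at a triple coincidence, so $E_1=0$.

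For a series $f(b)=\sum_qf_qb^q$, write $E[f]=\sum_qf_qE_q$. When $m+l=m'+l'$, Eq. (S1) removes all cross terms between different $q$ and gives

$$[\![(a_mB_l)^\dagger a_{m'}B_{l'}]\!]=\tfrac23E[T_{ml,m'l'}].\tag{S3}$$

Here $T$ is the matrix of the substitution $r\to br$, $Z\to Z$. With $s=(1+2b)/3$ and $t=(2+b)/3$, so that $2t-s=1$, its generating function is

$$\sum T_{ml,m'l'}\frac{x^my^lx'^{m'}y'^{l'}}{\sqrt{m!\,l!\,m'!\,l'!}}=e^{sxx'+tyy'+\sqrt2(1-t)(xy'+yx')}.\tag{S4}$$

*The square of $V$.* Insert

$$B(z)B^\dagger(z')=K\,[K+2a^\dagger(z')a(z)]+B^\dagger(z')B(z)$$

into $V^2$. The last term gives $U$. In the other term, the image sum in the first factor of $K$ unfolds the $z'$ integral onto the plane. Expanding about $z$ and doing the Gaussian integral gives

$$V^2=U+\sum_l2^{-l/2}[\![B_0^\dagger\big([a_0,a_l^\dagger]+2a_l^\dagger a_0\big)B_l]\!].$$

By Cauchy–Schwarz, the expectation of $[\![\epsilon B_l^\dagger B_{l'}]\!]$ has modulus at most $\sup|\epsilon|\,\langle V\rangle$. Also, $\sum_l2^{-l/2}T_{l0,0l}=\sum_l(1-t)^l=1/t$. Therefore, as quadratic forms,

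$$V^2=[1+O(L^{-3})]V+E\Big[\frac4{3t}\Big]+U.\tag{S5}$$

*First inequality.* Every integer $n$ obeys $n\le1+n(n-1)/2$. Applied to the occupation of the mode $a_0$, this gives $a_0^\dagger a_0\le[1+O(L^{-3})](1+B_0^\dagger B_0)$. The reproducing property at charge 2 gives $B_0^\dagger B_0\le[1+O(L^{-3})]V$. Place these bounds between $B_{10}^\dagger$ and $B_{10}$ and integrate:

$$E\big[\tfrac23t^{10}\big]\le[1+O(L^{-3})](V+U).\tag{S6}$$

*Second inequality.* Let $X_j=\sum_{m\ge j}u_{jm}a_m^\dagger B_{m-j}$, with $u_{jm}=\big[\binom mj2^{-m-1}\big]^{1/2}$. Note that $\sum_mu_{jm}^2=1$. After normal ordering, the three-body part of $[\![X_j^\dagger X_j]\!]$ is determined by

$$\sum_{m,m'}u_{jm}u_{jm'}T_{m'(m-j),\,m(m'-j)}=\sum_{i\ge0}\binom{i+j}j\frac{s^{i+j}t^i}{(2t^2)^{i+j+1}}=\frac{s^j}{t^{j+1}}.$$

For the first equality, fix the power $i$ of $yy'$ in Eq. (S4) and sum the binomial series in $m$ and $m'$. The second uses $2t-s=1$. Hence

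$$0\le[\![X_j^\dagger X_j]\!]\le(1+\delta_j)V+E\Big[\frac{2s^j}{3t^{j+1}}\Big],\tag{S7}$$

where $\delta_j=\sum_{m,m'}u_{jm}u_{jm'}\sup|\epsilon_{mm'}|$.

The distribution $u_{jm}^2$ is negative binomial, and its moments are polynomials in $j$. By Eq. (S2) and Cauchy–Schwarz, $\delta_j$ is at most $L^{-3}$ times a polynomial in $j$. The same estimates show that the sums above, and the weighted sum below, converge absolutely at fixed particle number.

*Choice of weights.* Take

$$Y(j)=\frac{(j-1)(2j+5)(j-7)(j-8)(j-12)(j-13)}{21840}=\sum_{n=0}^6y_n\binom jn.$$

Forward differences at $j=0$ give

$$1820\,(y_0,\dots,y_6)=(-3640,\ 3640,\ -1165,\ -485,\ 818,\ -470,\ 120).$$

We have $Y(0)=-2$, and $Y(j)\ge0$ for all integers $j\ge1$. Sum Eq. (S7) over $j\ge1$ with weights $2^{-j}Y(j)$. The required sums are

$$\sum_{j\ge0}2^{-j}\binom jn=2,\qquad\sum_{j\ge0}2^{-j}\binom jn\frac{s^j}{t^{j+1}}=2s^n.$$

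The total weight is $2+2\sum_ny_n=319/455$, and we obtain

$$0\le\Big[\frac{319}{455}+O(L^{-3})\Big]V+E\Big[\frac4{3t}\Big]+E[d],\qquad d(b)=\frac43\sum_ny_ns^n.\tag{S8}$$

The coefficients of $d$ are $d_q=2^{q+2}m_q/(1820\cdot3^7)$, where

$$(m_0,\dots,m_6)=(-1870428,\ 679623,\ -101778,\ 4653,\ 2112,\ -690,\ 120).$$

Since $E_1=0$, the only positive coefficients that matter are those with $q=3,4,6$. We compare them with the coefficients of $\frac9{40}\cdot\frac23t^{10}$:

| $q$ | $d_q$ | coefficient of $b^q$ in $\frac9{40}\cdot\frac23t^{10}$ |
|---|---|---|
| 3 | $<0.0375$ | $2304/3^{10}>0.0390$ |
| 4 | $<0.0340$ | $2016/3^{10}>0.0341$ |
| 6 | $<0.0078$ | $504/3^{10}>0.0085$ |

Thus $E[d]\le\frac9{40}E[\frac23t^{10}]$. Combining Eqs. (S5), (S6) and (S8),

$$V^2\ge\Big[\frac{269}{3640}-O(L^{-3})\Big]V+\Big[\frac{31}{40}-O(L^{-3})\Big]U.\tag{S9}$$

Since $269/3640>1/14$, the gap exceeds $\gamma_1$ by a fixed margin on the plane and on all sufficiently large tori.

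### S2. From photons to dark polaritons

Write $a[f]$ for the annihilator of the orbital $f$. Let $R$ be a one-body operator on the LLL with $0\le R\le\rho$. For $0\le\tau\le1$, define $V(\tau)$ by replacing $a(z)$ in Eq. (4) with $a_\tau(z)=a[e^{-\tau R/2}|z\rangle]$. Let $\kappa=\sup_z\langle z|z\rangle=1+O(L^{-3})$. We show that

$$\operatorname{gap}V(1)\ge\operatorname{gap}V_k-(k+1)^2\kappa^k\rho.\tag{S10}$$

Liu and Zhu [13] proved a bound of this form for fermions, using the boundedness of fermionic creation operators. Bosonic operators have no such bound. We use instead that a *zero mode* holds at most $k$ particles in the orbital of $a_\tau(z)$. The quantity estimated in Eq. (S11) also appears in the gap comparison method of Ref. [24].

Restrict to at most $N$ particles, and let $\hat R$ be the second quantization of $R$. The operator $V(\tau)$ lies between two positive, $N$-dependent multiples of $e^{-\tau\hat R/2}V_ke^{-\tau\hat R/2}$. Its gap $\lambda(\tau)$ is therefore positive, and the projector $\Pi(\tau)$ onto its kernel is smooth in $\tau$.

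*Removing one particle.* Let $\{f_n\}$ be an orthonormal basis of the LLL. For any unit vector $\psi$ with $\Pi\psi=0$, we claim that

$$\sum_n\|\Pi\,a[f_n]\psi\|^2\le(k+1)^2\kappa^k/\lambda.\tag{S11}$$

Take zero modes $\xi_n$ with $\sum_n\|\xi_n\|^2=1$, and set $\Xi=\sum_na[f_n]^\dagger\xi_n$. Commuting the annihilators to the right gives

$$a_\tau(z)^{k+1}\Xi=(k+1)a_\tau(z)^k\xi(z),\qquad\xi(z)=\sum_n\langle z|e^{-\tau R/2}|f_n\rangle\xi_n.$$

Since $R\ge0$, we have $\int\|\xi(z)\|^2d\nu\le1$. Each $\xi(z)$ is a zero mode, so $\|a_\tau(z)^k\xi(z)\|^2\le k!\,\kappa^k\|\xi(z)\|^2$. Hence $\langle\Xi|V(\tau)|\Xi\rangle\le(k+1)^2\kappa^k$, and

$$|\langle\Xi|\psi\rangle|^2\le\|(1-\Pi)\Xi\|^2\le(k+1)^2\kappa^k/\lambda.$$

Choosing $\xi_n\propto\Pi a[f_n]\psi$ proves Eq. (S11).

*Differentiating the gap.* Put $r_n=a[R^{1/2}f_n]$, so that $\hat R=\sum_nr_n^\dagger r_n$. In each term of $V(\tau)$, the deformation acts only on the $k+1$ interacting particles. Writing these as all particles minus the spectators gives

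$$\dot V=-\tfrac12\{\hat R,V\}+\sum_nr_n^\dagger Vr_n.$$

If $V\psi=\lambda\psi$, then $V-\lambda\ge-\lambda\Pi$, $R\le\rho$ and Eq. (S11) imply

$$\langle\psi|\dot V|\psi\rangle=\sum_n\langle r_n\psi|(V-\lambda)|r_n\psi\rangle\ge-\lambda\sum_n\|\Pi r_n\psi\|^2\ge-(k+1)^2\kappa^k\rho.\tag{S12}$$

On the plane, $\lambda$ need not be an eigenvalue, so we use approximate eigenvectors. Identify the ranges of $1-\Pi(\tau)$ by the unitary flow generated by $[\dot\Pi,\Pi]$. On this fixed space, $V$ is smooth and its derivative is the compression of $\dot V$. In particular, $\lambda$ is Lipschitz.

Choose a unit vector $\psi_\delta$ whose energy at $\tau+\delta$ is within $\delta^2$ of $\lambda(\tau+\delta)$. Then

$$\lambda(\tau+\delta)-\lambda(\tau)\ge\delta\,\langle\psi_\delta|\dot V|\psi_\delta\rangle-O(\delta^2).$$

The energy of $\psi_\delta$ at $\tau$ is $\lambda(\tau)+O(\delta)$, so $\|(V-\lambda)\psi_\delta\|\to0$ as $\delta\to0^+$. Equation (S12) therefore holds in this limit, and $\dot\lambda\ge-(k+1)^2\kappa^k\rho$ almost everywhere. Integrating over $\tau$ proves Eq. (S10), since $N$ was arbitrary.

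*Application to the dark band.* Split the untruncated site boson into its dark and bright parts, $S_A=\mathcal D_A+\mathcal B_A$. Identify the LLL isometrically with the dark band by sending $f$ to the polariton with photon amplitude $G^{-1/2}f$. With $R=\ln(G/G_-)$,

$$\mathcal D_A=-\beta_A\,a[G^{-1/2}|z_A\rangle]=-\beta_AG_-^{-1/2}a_{\tau=1}(z_A).$$

For any $\psi$, the function $a_{\tau=1}(z)^{k+1}\psi$ lies in the LLL of charge $k+1$. Equation (7) then gives

$$W\equiv\sum_A(\mathcal D_A^\dagger)^{k+1}\mathcal D_A^{k+1}\ge\frac{k!\,\sigma}{G_-^{k+1}}V(1).\tag{S13}$$

Every zero mode of $V(1)$ is also annihilated by $W$, so the two kernels coincide. They consist of the states (6). By Eq. (S10), $W$ has gap at least $\mu$. On the torus, $\mu>0$ implies $4\rho<1/14$, so the margin in Eq. (S9) absorbs the correction from $\kappa-1$.

### S3. Restoring the bright bands and the blockade

We regard blockaded states as the vectors of the untruncated Fock space with $S_A^{k+1}\psi=0$ for all $A$. On them, the energy equals the expectation of the free-boson Hamiltonian. Hence $\langle H\rangle\ge J\langle N_{\rm b}\rangle$, where $N_{\rm b}$ counts bright polaritons. The site modes are orthonormal, so $\sum_A\mathcal B_A^\dagger\mathcal B_A\le N_{\rm b}$.

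Let $Q_A$ project onto the vacuum of the single mode $\mathcal B_A$. We show below that every blockaded $\psi$ satisfies

$$\|Q_A\mathcal D_A^{k+1}\psi\|^2\le\frac{c_k}{(1-p)^k}\|\mathcal B_A\psi\|^2.\tag{S14}$$

Assume this for the moment, and let $\psi_0$ be the component of $\psi$ with $N_{\rm b}=0$. Then $\|\psi-\psi_0\|^2\le\langle N_{\rm b}\rangle$, and $\|\mathcal D_A^{k+1}\psi_0\|\le\|Q_A\mathcal D_A^{k+1}\psi\|$. Therefore

$$\operatorname{dist}(\psi,\ker W)^2\le\|\psi-\psi_0\|^2+\frac{\langle\psi_0|W|\psi_0\rangle}\mu\le\Big[1+\frac{c_k}{(1-p)^k\mu}\Big]\frac{\langle H\rangle}J.$$

The states in $\ker W$ are blockaded and have zero energy. This proves $\ker H=\ker W$ and Eq. (9).

It remains to prove Eq. (S14), which involves only two modes. Drop the site label, and let $p$ denote the actual dark weight $[\mathcal D,\mathcal D^\dagger]$. This suffices because the bound increases with $p$. There is a normalized mode $c$, orthogonal to $S$, such that

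$$\mathcal D=\sqrt p\,\big(\sqrt p\,S+\sqrt{1-p}\,c\big),\qquad\mathcal B=\sqrt{1-p}\,\big(\sqrt{1-p}\,S-\sqrt p\,c\big).$$

Both quadratic forms in Eq. (S14) conserve the total number $n$ in these two modes. We may therefore fix $n\ge k+1$.

*Case $k=1$.* In the basis $|n_c,n_S\rangle$, write $\psi=u|n,0\rangle+v|n-1,1\rangle$. Put $y=(n-1)p$ and $u'=v\sqrt{1-p}-u\sqrt{np}$. Then

$$\frac{\|\mathcal B\psi\|^2}{1-p}=|u'|^2+y|v|^2,\qquad\|Q\mathcal D^2\psi\|^2=y(1-p)^{n-1}\big|(1+y)v-\sqrt{1-p}\,u'\big|^2.$$

By Cauchy–Schwarz, the second quantity divided by the first is at most

$$(1-p)^{n-1}\big[(1+y)^2+y(1-p)\big]\le e^{-y}(1+3y+y^2)\le5/e<2.$$

*Case $k=2$.* Suppose a vector $\xi$ has $n$ quanta in total and at most $j$ in $S$. In the state with all $n$ quanta in the dark mode, the occupation of $S$ is binomially distributed. With $y=np$, it follows that

$$\frac{\|Q\mathcal D^j\xi\|^2}{\|\xi\|^2}\le y^j\sum_{i\le j}\binom nip^i(1-p)^{n-i}\le\frac{e^{-y}}{(1-p)^j}\sum_{i\le j}\frac{y^{i+j}}{i!}\le\frac{M_j}{(1-p)^j}.$$

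Maximizing term by term gives $M_1=e^{-1}+4e^{-2}<1$ and $M_2=4e^{-2}+27e^{-3}+128e^{-4}<4.24$.

Since $S^3\psi=0$, we have $\mathcal D^3\psi=-(S^2+\mathcal DS+\mathcal D^2)\mathcal B\psi$. The vector $\mathcal B\psi$ is blockaded, and $S$ and $S^2$ both have norm $\sqrt2$ on blockaded vectors. Hence

$$\|Q\mathcal D^3\psi\|\le\frac{2\sqrt2+\sqrt{4.24}}{1-p}\,\|\mathcal B\psi\|.$$

The square of the numerator is less than 24, which completes the proof.

### S4. Square arrays and the spin model

Projecting a plane wave $e^{i\mathbf Q\cdot\mathbf r}$ onto an LLL of magnetic length $\ell$ gives $e^{-Q^2\ell^2/4}$ times a unitary. Poisson summation over the array then shows that, for $F$ of charge $n$,

$$(1-e_n)\int|F|^2d\nu\le\phi\sum_A|F(z_A)|^2\le(1+e_n)\int|F|^2d\nu.\tag{S15}$$

This holds on the plane and on any torus commensurate with the array. We may therefore take

$$G_\pm=\frac{1\pm\eta e_1}{1-\eta},\qquad\sigma=\frac{|\beta|^{2k+2}(1-e_{k+1})}\phi.$$

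Substituting into Eq. (8) and dropping a factor $(1-\eta e_1)^{-k-1}\ge1$ gives Eq. (10). The dark weight is at most $\kappa|\beta|^2/G_-\le1.01\phi\eta$ for $\phi\le1/4$ and large $L$.

The $e_n$ increase with $\phi$. At $\phi=1/4$, we have $e_1<0.0075$ and $e_2<0.181$, so $8\operatorname{artanh}e_1<0.061<\gamma_1$. At $\phi=1/5$, we have $e_1<0.00156$, $e_2<0.081$ and $e_3<0.314$. These give $\mu\ge0.0108\,\eta^2$ for $k=1$ and $\mu\ge0.0057\,\eta^3$ for $k=2$. With $p\le0.202$, Eq. (11) follows.

For the spin model, we need the kernel and band gap of $t_{AB}$. The sum rule of Ref. [25] states that $\sum_n\chi(n)e^{-\pi|n|^2/2}f(n)=0$ for every entire $f$ bounded by a multiple of $e^{c|n|^2}$ with $c<\pi/2$. As observed in Ref. [8], it implies that $t_{AB}$ annihilates all sampled LLL functions.

Next, the identity $\chi(n_A-n_B)=\chi(n_A)\chi(n_B)e^{-i\pi\,\mathrm{Im}(n_A\bar n_B)}$ gives

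$$t_{AB}=J\chi(n_A)\chi(n_B)\,e^{-\frac\pi2(1-\phi)|n_A-n_B|^2-i\pi(1-\phi)\,\mathrm{Im}(n_A\bar n_B)}.\tag{S16}$$

Up to the signs and the factor $J$, this is the Gram matrix of coherent orbitals at flux $\phi-1$. It is therefore positive semidefinite, and its nonzero spectrum is that of $J\sum_A|z_A\rangle\langle z_A|$ at that flux. Because $1-\phi<1$, this operator is bounded below by some $J'>0$ on the plane [19]. Twisted tori are Bloch fibers of the planar problem and obey the same bound. Explicitly, Eq. (S15) allows

$$J'\ge\frac{J}{1-\phi}\Big[2-\vartheta\Big(\frac1{2-2\phi}\Big)^2\Big],$$

which exceeds $0.447J$ at $\phi=1/5$.

On a torus of $M$ sites, $t_{AB}$ thus has rank $(1-\phi)M$. By Eq. (S15), the sampled LLL has dimension $\phi M$, so it is the whole kernel. Bloch decomposition gives the same conclusion on the plane.

Sections S2 and S3 now apply with this kernel as the dark band. One sets $|\beta_A|=1$, takes $G=\sum_A|z_A\rangle\langle z_A|$ and $G_\pm=(1\pm e_1)/\phi$, and replaces $J$ by $J'$. The result is Eqs. (9) and (10) with $\eta=1$, as stated in the main text.
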